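# The Viterbi process without convexity, and exponential stability uniform in temperature

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the maximum a posteriori path of a hidden Markov model converges almost surely as the horizon grows, in any dimension and with no convexity assumption. The main hypotheses are a drift condition and injectivity of the observation score. For smooth models the convergence is exponential. On the torus we obtain one exponential forgetting rate valid at every temperature, which covers both the Viterbi recursion and the nonlinear filter. The same theorem gives a viscosity-independent convergence rate for the randomly kicked Hamilton–Jacobi equation, answering a question of Iturriaga, Khanin and Zhang.

## 1. Introduction and results

Let $\hat X^n=(\hat X^n_0,\dots,\hat X^n_n)$ be the maximum a posteriori (MAP) path of a hidden Markov model (HMM), given $Y_0,\dots,Y_n$. If $\hat X_m=\lim_n\hat X^n_m$ exists almost surely for every $m$, the limit is called the *Viterbi process*.

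### Known results

For finite state spaces, existence is proved by finding blocks of observations that force the path through a given state [4, 11, 12].

For continuous state spaces, the general results rely on convexity. Chigansky and Ritov [5] treat one-dimensional models with log-concave transitions and strongly log-concave observations, and obtain a superpolynomial rate. They describe the connection with filter stability as elusive. Whiteley, Jones and Domanski [14] obtain exponential bounds in $\mathbb R^d$ under "decay-convexity", which makes the posterior strongly log-concave. They leave ergodic properties open.

Nonconvex random actions have been studied for the Hamilton–Jacobi equation on the torus, with quadratic kinetic energy and i.i.d. kicks. Following the one-dimensional theory of [6], Iturriaga and Khanin [7] proved uniqueness of the global minimizer under conditions on the support of the kicks. Khanin and Zhang [9] proved its hyperbolicity, and Iturriaga, Khanin and Zhang [8] proved exponential convergence of inviscid solutions.

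For viscosity $\nu>0$, exponential convergence goes back to Sinai [13], but the rate obtained vanishes as $\nu\to0$. The introduction of [8] asks whether there is a uniform rate. Khanin, Zhang and Zhang [10] proved this for one deterministic kick repeated periodically, and stated that they expect it for random kicks. To my knowledge the random case has remained open.

### Setting

Let $(S,\mathrm d)$ be a metric space whose closed balls are compact, and fix $o\in S$. Let $\beta\in C(S)$. Let $\gamma:S\times\mathbb R^p\to\mathbb R$ be such that $\gamma$, $\nabla_y\gamma$ and $\nabla_y^2\gamma$ are jointly continuous. We call
$$\sigma(x,y)=\nabla_y\gamma(x,y)$$
the *score*.

The *environment* $(\alpha_k,Y_k)_{k\in\mathbb Z}$ is a stationary ergodic sequence in $C(S\times S)\times\mathbb R^p$. Put $\gamma_k=\gamma(\cdot,Y_k)$ and
$$c_k(x,x')=\alpha_k(x,x')+\gamma_k(x'),\qquad H_{s,t}(x)=\sum_{k=s+1}^t c_k(x_{k-1},x_k).$$
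A MAP path $\hat X^n$ is any minimizer of
$$U_n(x)=\beta(x_0)+\gamma_0(x_0)+H_{0,n}(x).$$
For an HMM, $\beta$, $\alpha_k\equiv\alpha$ and $\gamma$ are minus the logarithms of the initial, transition and observation densities. The observations need not come from that model.

Below, a *stationary* sequence means a function of the environment composed with the shifts. We make two assumptions.

**(A1)** Let $\mathcal G$ be generated by all the $\alpha_k$ and by the $Y_k$ with $k\ne0$. The conditional law of $Y_0$ given $\mathcal G$ has a Lebesgue density $\varrho$.

**(A2)** There are a continuous $V\ge0$ with compact sublevel sets and $V(o)=0$, constants $\rho\in[0,1)$ and $C$, an integrable stationary sequence $b_k\ge1$, and a finite random $B\ge0$, such that
$$c_k(x,x')\ge V(x')-\rho V(x)-b_k,\qquad \beta+\gamma_0\ge V-B,$$
$$\alpha_k,\gamma_k\ge-b_k,\qquad \gamma_k(o)\le b_k,\qquad \alpha_k(x,o)\vee\alpha_k(o,x)\le CV(x)+b_k .$$

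Assumption (A1) holds whenever $Y$ comes from a stationary HMM with Lebesgue observation densities and $\alpha$ is deterministic. Assumption (A2) is a drift condition. On a compact space one can take $V=0$.

Let $A_{s,t}(a,a')$ be the minimum of $H_{s,t}$ over paths with $x_s=a$ and $x_t=a'$. A segment attaining this minimum is *minimizing*. A *ground state* is a path in $S^{\mathbb Z}$ whose finite segments are all minimizing and which satisfies $\log^+V(x_k)=o(|k|)$. Two distinct ground states are *twins* if $\sigma(x_k,Y_k)=\sigma(x'_k,Y_k)$ for all $k$.

### Results

The statements hold simultaneously for all choices of the minimizers $\hat X^n$.

**Theorem 1.** *Assume (A1) and (A2).*

*(a) There is a stationary sequence $\bar\sigma_k$ such that, almost surely,*
$$\frac1n\sum_{k=0}^n 1\wedge|\sigma(\hat X^n_k,Y_k)-\bar\sigma_k|\to0 .$$

*(b) Either twins exist almost surely, or there is almost surely exactly one ground state $x^*$.*

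*(c) In the second case, almost surely, $\frac1n\sum_{k=0}^n1\wedge \mathrm d(\hat X^n_k,x^*_k)\to0$, and $\sigma(\hat X^n_m,Y_m)$ converges as $n\to\infty$ for every $m$.*

*(d) If $\sigma(\cdot,y)$ is injective for almost every $y$, then the second case holds and the Viterbi process exists.*

For $Y_k=h(X_k)+{}$Gaussian noise, the condition in (d) says that $h$ is injective. Parts (a) and (c) give laws of large numbers for the decoded path, and (a) needs no identifiability.

**Theorem 2.** *Assume (A1) and (A2), with $S=\mathbb R^d$ or $\mathbb T^d$. Suppose that $\alpha_k$ and $\gamma$ are $C^2$, and that $\sigma(\cdot,y)$ is an injective immersion for almost every $y$. Then there is a deterministic $\lambda>0$ such that, almost surely, for every $m$,*
$$\limsup_{n\to\infty}\frac1n\log|\hat X^n_m-\hat X_m|\le-\lambda .$$

For the third theorem, let $S=\mathbb T^d$ and
$$\gamma(x,y)=\gamma^\circ(x)-y\cdot h(x),$$
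where $\gamma^\circ\in C^3$ and $h:\mathbb T^d\to\mathbb R^p$ is a $C^3$ embedding. This includes additive Gaussian noise, after dropping a term that depends only on $y$. For a temperature $T>0$ define
$$\mathcal L^T_k\psi(x')=\gamma_k(x')-T\log\int e^{-(\psi(x)+\alpha^T(x,x'))/T}\,dx .$$
At zero temperature put $\mathcal L^0_k\psi(x')=\gamma_k(x')+\min_x[\psi(x)+\alpha(x,x')]$. Write $\mathcal L^T_{s,t}=\mathcal L^T_t\cdots\mathcal L^T_{s+1}$. We consider two cases.

**(F)** $\alpha^T=\alpha$ is any $C^3$ function. Up to additive constants, $\mathcal L^1$ is the recursion for minus the logarithm of the filter density, and $\mathcal L^0$ is the Viterbi recursion.

**(HJ)** For a fixed $v\in\mathbb R^d$,
$$\alpha^T(x,x')=-T\log\sum_{j\in\mathbb Z^d}e^{-|x'-x-v+j|^2/2T},\qquad \alpha(x,x')=\min_{j\in\mathbb Z^d}\tfrac12|x'-x-v+j|^2 .$$
By the Hopf–Cole and Lax–Oleinik formulas, $\mathcal L^{2\nu}$ is, up to additive constants, the solution operator of
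$$\partial_t\psi+\tfrac12|\nabla\psi+v|^2=\nu\Delta\psi+\sum_k\gamma_k(x)\,\delta(t-k).$$

**Theorem 3.** *In either case, assume (A1), $\mathbb E|Y_0|<\infty$ and $\mathbb E\log^+\varrho(Y_0)<\infty$. There are a deterministic $\lambda>0$ and an almost surely finite random $C_*$ such that*
$$\sup_{T\ge0}\ \sup_{\psi,\psi'\in C(\mathbb T^d)}\operatorname{osc}\big(\mathcal L^T_{s,t}\psi-\mathcal L^T_{s,t}\psi'\big)\le C_*e^{-\lambda n}$$
*for all $n\ge1$, both for $(s,t)=(0,n)$ and for $(s,t)=(-n,0)$.*

In particular, $\mathcal L^T_{-n,0}\psi$ converges modulo constants to the stationary solution, with rate and prefactor independent of the viscosity.

The hypotheses of [8, Theorem 1] imply ours: by the Loomis–Whitney inequality, their density assumption gives $\varrho\in L^{p/(p-1)}$. So Theorem 3 answers their question. It also removes independence and all conditions on the support of the kicks.

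**Scope.** We need positive densities and continuously distributed observations, so our results do not contain the earlier ones for discrete observations or sparse transition matrices. Theorem 3 is proved only on the torus and in discrete time.

**Method and credit.** The main new step in Theorem 1 is to construct a stationary corrector and use the fact that, far away, it hardly depends on any fixed observation. The construction borrows from Kingman's decomposition of subadditive processes and from weak KAM theory. Lemma 2 is a version of the nondegeneracy estimates of [7, 9]. Theorem 2 uses a discrete Caccioppoli inequality in place of Pesin theory. For Theorem 3 we show that $O(\log(1/T))$ steps contract Hilbert's projective metric by a power of $T$. That metric was used for filters in [1], and Laplace's method on long windows appears in [10].

We complete the probability space, so that suprema over paths are measurable. The letter $C$ denotes constants that may change from line to line.

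## 2. Confinement and isolation

Summing the drift inequality shows that $U_n$ has compact sublevel sets. The same holds for $H_{s,t}$ with endpoints in a compact set. Hence minimizers exist and $A_{s,t}$ is continuous.

**Lemma 1.** *There are $\vartheta<1$, an integrable stationary sequence $R_k$, and a finite random $B'$ such that every minimizing segment on $[s,t]$ satisfies*
$$V(x_k)\le R_k+C\big(\vartheta^{k-s}V(x_s)+\vartheta^{t-k}V(x_t)\big),$$
*and $V(\hat X^n_k)\le R_k+B'\vartheta^k$ for all $0\le k\le n$.*

*Proof.* For $s\le i<j\le t$, compare $x$ with the path obtained by putting $o$ at all times strictly between $i$ and $j$. By (A2),
$$(1-\rho)\sum_{i<k<j}V(x_k)-\rho V(x_i)-\sum_{k=i}^jb_k\le CV(x_i)+CV(x_j)+2\sum_{k=i}^jb_k .$$
Put $v_k=V(x_k)$ for $s<k<t$ and $v_k=0$ otherwise. Obtain $b'$ from $b$ by adding $V(x_s)$ at time $s$ and $V(x_t)$ at time $t$. Then, for all integers $i<j$,
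$$\sum_{i<k<j}v_k\le C_1\Big(v_i+v_j+\sum_{k=i}^jb'_k\Big).\tag{1}$$
Fix $k$, and let $\Sigma_r=\sum_{|j-k|\le r}v_j$ and $\vartheta=C_1/(1+C_1)$. By (1),
$$\Sigma_{r-1}\le\vartheta\Big(\Sigma_r+\sum_{|j-k|\le r}b'_j\Big).$$
Since $\Sigma_r$ is bounded, iteration gives $v_k\le(1-\vartheta)^{-1}\sum_j\vartheta^{|j-k|}b'_j$. This proves the first claim, with $R_k=(1-\vartheta)^{-1}\sum_j\vartheta^{|j-k|}b_j$.

For the second, put $v_k=V(\hat X^n_k)$ on $[0,n]$ and $v_k=0$ elsewhere. Obtain $b'$ by adding $B+|\beta(o)|$ to $b_0$. Putting $o$ at all times in $(i,j)\cap[0,n]$ again gives (1). ∎

Let $K_k=\{V\le R_k+1\}$. Call a path *confined* if $x_k\in K_k$ at all its times. Lemma 1 has three consequences.

- Since $R_k=o(|k|)$, the ground states are exactly the confined bi-infinite minimizing paths.
- Ground states exist, as limit points of the minimizers on $[-N,N]$ with both endpoints at $o$.
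- All MAP paths are confined from some finite random time $k_0$ on. For each $m$, all the points $\hat X^n_m$ lie in the compact set $\hat K_m=\{V\le R_m+B'\}$.

For compact $K\subset S$ and $f\in C(K)$, let $F(y)=\min_K[f+\gamma(\cdot,y)]$. Say that $y$ is *$\tau$-regular* for $f$ if, for every minimizer $\xi$ and every $x\in K$,
$$f(x)+\gamma(x,y)-F(y)\ge\frac{|\sigma(x,y)-\sigma(\xi,y)|^2}{12p\tau}.\tag{2}$$
Let $\pi_K(\tau)$ be the supremum, over all $\mathcal G$-measurable random $f\in C(K)$, of the probability that $Y_0$ is not $\tau$-regular for $f$.

**Lemma 2.** *Let $r\ge1$, and let $M$ bound $|\nabla_y\gamma|$ and $\|\nabla_y^2\gamma\|$ on $K\times[-r-2,r+2]^p$. For $\tau\ge M$,*
$$\pi_K(\tau)\le\mathbb P(|Y_0|>r)+\mathbb P(\varrho(Y_0)>r)+C_pMr^{p+1}/\tau .\tag{3}$$
*In particular, $\pi_K(\tau)\to0$ as $\tau\to\infty$.*

*Proof.* Fix $f$. On the cube $[-r-2,r+2]^p$, the function $F$ is $M$-Lipschitz and $M|y|^2/2-F(y)$ is convex. Along each coordinate line, the second derivative of this convex function is therefore a positive measure of mass at most $8Mr$.

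Apply the Hardy–Littlewood maximal inequality on each line, and then Fubini's theorem. Outside a subset of $[-r,r]^p$ of volume at most $C_pMr^p/\tau$, each of these measures gives mass at most $2\tau t$ to the interval of radius $t\le1$ centred at $y$. For such $y$,
$$F(y+te_i)+F(y-te_i)-2F(y)\ge-2\tau t^2\qquad(|t|\le1,\ 1\le i\le p).$$

Let $q$ be the left side of (2), and let $a=\sigma_i(x,y)-\sigma_i(\xi,y)$. Use $x$ to bound $F(y+te_i)$ and $\xi$ to bound $F(y-te_i)$. This shows that the second difference above is at most $q+ta+Mt^2$. Hence $q\ge-ta-3\tau t^2$. Taking $t=-a/(6\tau)$ gives $q\ge a^2/(12\tau)$, and summing over $i$ gives (2).

Finally, condition on $\mathcal G$ and integrate $\varrho\,\mathbf 1_{\{\varrho\le r\}}$ over the exceptional set. This gives (3). ∎

## 3. Proof of Theorem 1

### 3.1 A stationary corrector

**Lemma 3.** *There are stationary sequences $\varphi_k\in\mathbb R$, $u_k\in C(S)$ and $Q_k<\infty$ with the following properties. The reduced cost*
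$$\bar c_k(x,x')=c_k(x,x')-\varphi_k+u_{k-1}(x)-u_k(x')$$
*is nonnegative. Every confined minimizing segment on $[s,t]$, with $t-s\ge3$, has total reduced cost at most $Q_s+Q_t$.*

*Proof.* Put $a_{s,t}=A_{s,t}(o,o)$. For $s<k<t$,
$$0\le a_{s,k}+a_{k,t}-a_{s,t}\le J_k:=C(R_{k-1}+R_{k+1}+b_k+b_{k+1}).\tag{4}$$
The lower bound follows by concatenation. For the upper bound, replace $x_k$ by $o$ in a minimizer for $a_{s,t}$, and use (A2) and Lemma 1.

Let
$$\varphi^n_k=\frac1n\sum_{j=k+1}^{k+n}(a_{k-1,j}-a_{k,j}).$$
By (4), each summand is bounded in absolute value by the integrable variable $|c_k(o,o)|+J_k$. So a subsequence of $\varphi^n_0$ converges weakly in $L^1$ to some $\varphi_0$. Along that subsequence, $\varphi^n_k$ converges weakly to the shift $\varphi_k$ of $\varphi_0$.

For fixed $s<t$, telescoping gives
$$\sum_{k=s+1}^t\varphi^n_k=\frac1n\sum_{j=t+1}^{t+n}(a_{s,j}-a_{t,j})+O_{L^1}(1/n).$$
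By (4), the sums $\Phi_{s,t}=\sum_{k=s+1}^t\varphi_k$ therefore satisfy
$$a_{s,t}-J_t\le\Phi_{s,t}\le a_{s,t}.\tag{5}$$

Define
$$u_t(x)=\inf_{s<t}\,[A_{s,t}(o,x)-\Phi_{s,t}].$$
Since $A_{s,t}(o,x)+c_{t+1}(x,o)\ge a_{s,t+1}\ge\Phi_{s,t+1}$, the infimum is finite. For $x$ in a compact set, Lemma 1 places the penultimate point of a minimizer for $A_{s,t}(o,x)$ in a compact set independent of $s$. The functions $A_{s,t}(o,\cdot)$, $s<t$, are thus locally equicontinuous, and $u_t$ is continuous. Appending one step to a path shows that $\bar c_k\ge0$.

For every path,
$$\sum_{k=s+1}^t\bar c_k(x_{k-1},x_k)=u_s(x_s)+H_{s,t}(x)-u_t(x_t)-\Phi_{s,t}.\tag{6}$$
If the path is minimizing, (5) gives
$$H_{s,t}(x)\le c_{s+1}(x_s,o)+\Phi_{s+1,t-1}+J_{t-1}+c_t(o,x_t).$$
So (6) is at most
$$[u_s(x_s)+c_{s+1}(x_s,o)-\varphi_{s+1}]+[J_{t-1}+c_t(o,x_t)-u_t(x_t)-\varphi_t].$$
Let $Q_k$ be the maximum over $K_k$ of these two brackets, each evaluated at time $k$. ∎

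Let $\mathcal Z$ be the set of confined bi-infinite paths of zero total reduced cost. By (6), these are ground states. Let $\mathcal Z^L_k$ be the set of confined paths on $[k-L,k+L]$ of total reduced cost at most $1/L$. By compactness:

**(C)** Every sequence $z^L\in\mathcal Z^L_0$, with $L\to\infty$, has a subsequence converging coordinatewise to a member of $\mathcal Z$.

By recurrence, $Q_k$ has a finite lower limit at both $+\infty$ and $-\infty$. Hence every ground state has finite total reduced cost, and so its restrictions belong to $\mathcal Z^L_k$ for all large $|k|$. By stationarity, $\mathcal Z^L_0\neq\emptyset$ almost surely. Thus $\mathcal Z\ne\emptyset$ by (C).

**Lemma 4.** *Almost surely, for each $k$, all $x\in\mathcal Z$ have the same score $\bar\sigma_k=\sigma(x_k,Y_k)$.*

*Proof.* It suffices to take $k=0$. Fix a compact set $K$ and numbers $\tau,\varepsilon>0$.

The restriction $u_0|_K$ is a random element of a separable Banach space. So there is a random $\tilde u_0\in C(K)$, depending on the environment only at times in some interval $(-n,n)$, such that
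$$\mathbb P\big(\max_K|u_0-\tilde u_0|>\varepsilon\big)<\varepsilon .$$
Its shifts $\tilde u_{-n}$ and $\tilde u_n$ do not involve $Y_0$. Hence the function
$$f(\xi)=\min_{a\in K}[\tilde u_{-n}(a)+A_{-n,0}(a,\xi)]-\gamma_0(\xi)+\min_{a\in K}[A_{0,n}(\xi,a)-\tilde u_n(a)]$$
is $\mathcal G$-measurable.

Suppose that $K_{-n},K_0,K_n\subset K$, and that $|u_{\pm n}-\tilde u_{\pm n}|\le\varepsilon$ on $K$. By (6), $f+\gamma_0\ge\Phi_{-n,n}-2\varepsilon$ everywhere, while $f(x_0)+\gamma_0(x_0)\le\Phi_{-n,n}+2\varepsilon$ for every $x\in\mathcal Z$. So each such $x_0$ minimizes $f+\gamma_0$ to within $4\varepsilon$.

By (2), the set $\{\sigma(x_0,Y_0):x\in\mathcal Z\}$ has diameter at most $2\sqrt{48p\tau\varepsilon}$, except with probability at most
$$3\,\mathbb P(K_0\not\subset K)+2\varepsilon+\pi_K(\tau).$$
Let $\varepsilon\to0$, then $\tau\to\infty$, then let $K$ run through balls increasing to $S$. ∎

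### 3.2 Part (a)

By the ergodic theorem, there are times $t_n\le n$ with $n-t_n=o(n)$ along which $Q_{t_n}$ is bounded. By Lemma 3, the reduced cost of $\hat X^n$ on $[k_0,t_n]$ is bounded in $n$. So, for fixed $L$, the restriction of $\hat X^n$ to $[k-L,k+L]$ belongs to $\mathcal Z^L_k$ for all but $o(n)$ times $k\le n$.

By the ergodic theorem again, the upper limit of the average in (a) is at most
$$\mathbb E\Big[1\wedge\sup_{z\in\mathcal Z^L_0}|\sigma(z_0,Y_0)-\bar\sigma_0|\Big].$$
This tends to $0$ as $L\to\infty$, by (C) and Lemma 4.

### 3.3 Part (b)

The event that $\mathcal Z$ is a singleton is shift invariant. If it has probability zero, Lemma 4 gives twins almost surely.

Otherwise $\mathcal Z=\{x^*\}$ almost surely. Fix $\varepsilon>0$. By (C), for large $L$ the event
$$\bar c_k(z_{k-1},x^*_k)+\bar c_k(x^*_{k-1},z_k)\le\varepsilon\quad\text{for all }z\in\mathcal Z^L_k$$
has positive probability. It therefore occurs at arbitrarily remote times $s<0<t$.

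Let $x$ be any ground state. Its restrictions lie in $\mathcal Z^L_s$ and $\mathcal Z^L_t$ when these times are remote enough. Replacing $x$ by $x^*$ on $[s,t-1]$ then gives a path of reduced cost at most $2\varepsilon$ on $[s-1,t]$. Since $x$ is minimizing, its own reduced cost there is at most $2\varepsilon$. Let $s\to-\infty$, $t\to\infty$ and $\varepsilon\to0$. We get $x\in\mathcal Z$, so $x=x^*$.

### 3.4 Parts (c) and (d)

The first claim in (c) is proved as in §3.2, using $\mathcal Z=\{x^*\}$. Uniqueness and compactness also give:

**(U)** As $L\to\infty$, the confined minimizing segments on $[-L,L]$ converge to $x^*$ in each coordinate, uniformly over the segments.

Exchanging the tails of two paths between times $k-1$ and $k$ changes the sum of their costs by
$$w_k(x,x')=c_k(x_{k-1},x'_k)+c_k(x'_{k-1},x_k)-c_k(x_{k-1},x_k)-c_k(x'_{k-1},x'_k).$$
Let $W_L$ be the supremum of $|w_{2L}(x,x')|$ over confined minimizing segments $x,x'$ on $[L,3L]$. By (U) and stationarity, $W_L\to0$ in probability.

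Let $L>m\vee k_0$ and $n\ge3L$. Exchange the tails of $\hat X^{3L}$ and $\hat X^n$ at $k=2L$. Neither $U_{3L}$ nor $U_n$ can decrease, so each increases by at most $W_L$. Therefore $\hat X^n_m$ minimizes $f_{3L}+\gamma_m$ to within $W_L$, where
$$f_N(\xi)=\min\{U_N(z):z_m=\xi\}-\gamma_m(\xi).\tag{7}$$
This function is continuous and does not involve $Y_m$.

Apply Lemma 2 at time $m$. For every compact $K$ and every $\tau$,
$$\sup_{n,n'\ge3L}|\sigma(\hat X^n_m,Y_m)-\sigma(\hat X^{n'}_m,Y_m)|\le2\sqrt{12p\tau W_L},$$
except with probability at most $\mathbb P(k_0\ge L)+\mathbb P(\hat K_m\not\subset K)+\pi_K(\tau)$. Here the supremum is also over all choices of minimizers. It thus tends to zero in probability. Being monotone in $L$, it tends to zero almost surely. This proves (c).

An injective score excludes twins. It also has a continuous inverse on the image of $\hat K_m$. So (d) follows from (b) and (c). ∎

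## 4. Proof of Theorem 2

In this section, the only smoothness of $\alpha_k$ that we use is that it is $C^2$ near $(x^*_{k-1},x^*_k)$.

If $z$ differs from $x^*$ at finitely many times, let $\mathcal E(z)=H_{-N,N}(z)-H_{-N,N}(x^*)$ for large $N$. If $z$ differs from $\hat X$ at finitely many times, let $\hat{\mathcal E}(z)=U_N(z)-U_N(\hat X)$ for large $N$.

Let $\kappa_k$ be the largest number in $[0,1]$ such that
$$\mathcal E(z)\ge\kappa_k|z_k-x^*_k|^2\quad\text{whenever }z_k\in K_k.\tag{8}$$
This sequence is stationary.

**Lemma 5.** *Almost surely $\kappa_k>0$. Also, for each $m$ there is almost surely $\hat\kappa_m>0$ such that $\hat{\mathcal E}(z)\ge\hat\kappa_m|z_m-\hat X_m|^2$ whenever $z_m\in\hat K_m$.*

*Proof.* Let $x^N$ be a minimizer on $[-N,N]$ with both endpoints at $o$. By (U), $x^N\to x^*$. Consider the $\mathcal G$-measurable functions
$$A_{-N,0}(o,\cdot)-\gamma_0+A_{0,N}(\cdot,o)$$
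on a compact set $K$. By Fatou's lemma, with probability at least $1-\pi_K(\tau)$, the point $Y_0$ is $\tau$-regular for infinitely many of them.

Suppose this happens and $K_0\subset K$. Let $z$ agree with $x^*$ outside $(-j,j)$, with $z_0\in K$. Replace $x^N$ by $z$ on $(-j,j)$, apply (2), and let $N\to\infty$ along the regular indices. This gives
$$\mathcal E(z)\ge\frac{|\sigma(z_0,Y_0)-\sigma(x^*_0,Y_0)|^2}{12p\tau}.\tag{9}$$
An injective $C^1$ immersion is bi-Lipschitz on compact sets. Letting $\tau\to\infty$ and then enlarging $K$ proves the first claim.

The second claim has the same proof, using $\hat X^N\to\hat X$ and the functions (7). ∎

**Proposition 6.** *There is a deterministic $\lambda_0>0$ with the following property. Almost surely, for each integer $i$ and all large $n$, there is $k\in(in,(i+1)n]$ such that*
$$|w_k(x,x')|\le e^{-\lambda_0n}$$
*for all confined minimizing segments $x,x'$ on $[in,(i+1)n]$.*

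*Proof.* **Step 1: a gradual exchange is cheap.** Put
$$M_k=\nabla_1\nabla_2c_k(x^*_{k-1},x^*_k),\qquad g_k=\frac{1+\|M_k\|}{\sqrt{\kappa_{k-1}\kappa_k}} .$$
For a block $I=[s,t]$ define
$$G_I=\sum_{s<j\le t}g_j^{-1},\qquad \eta_k=G_I^{-1}\sum_{s<j\le k}g_j^{-1},$$
so that $\eta$ rises from $0$ to $1$ across $I$. For a minimizing segment $x=x^*+\delta$ close to $x^*$ on $I$, set $\mu_I(x)=\max_{k\in I}\kappa_k|\delta_k|^2$ and
$$\Theta_I(x)=H_I(x^*+\eta\delta)+H_I(x^*+(1-\eta)\delta)-H_I(x^*)-H_I(x).$$

Let $\mathcal B$ be the Hessian form of $H_I$ at $x^*$, in all the variables including the endpoints. The linear terms in $\Theta_I$ cancel, so
$$\Theta_I(x)=-\mathcal B(\eta\delta,(1-\eta)\delta)+o(|\delta|^2).$$
Both $x$ and $x^*$ are critical in the interior variables, and $\eta(1-\eta)$ vanishes at the endpoints. Hence
$$\mathcal B(\delta,\eta(1-\eta)\delta)=o(|\delta|^2).$$
Add this quantity to the previous expression. The diagonal blocks of $\mathcal B$ cancel, leaving
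$$\Theta_I(x)=-\sum_{s<k\le t}(\eta_k-\eta_{k-1})^2\,\delta_{k-1}^{\top}M_k\delta_k+o(|\delta|^2).$$
Since $|\delta_{k-1}^\top M_k\delta_k|\le g_k\mu_I(x)$, for a fixed environment and block we obtain
$$\Theta_I(x)\le\big(G_I^{-1}+o(1)\big)\mu_I(x)\qquad\text{as }\delta\to0.\tag{10}$$

Also, $w_{s+1}$ is a double integral of the mixed derivative of $c_{s+1}$. So, for $x,x'$ close enough to $x^*$,
$$|w_{s+1}(x,x')|\le4g_{s+1}\big(\mu_I(x)\vee\mu_I(x')\big).\tag{11}$$

**Step 2: good blocks.** Call $I=[s,s+N]$ *good* if all confined minimizing segments $x,x'$ on $[s-L,s+N+L]$ satisfy
$$\max_{k\in I}|x_k-x^*_k|<\tfrac14,\qquad\Theta_I(x)\le\tfrac14\mu_I(x),\qquad|w_{s+1}(x,x')|\le4\Gamma\big(\mu_I(x)\vee\mu_I(x')\big).$$
By the ergodic theorem, $G_I\to\infty$ as $N\to\infty$. Choose $N$ and $\Gamma$ so that the event $\{G_I\ge8,\ g_{s+1}\le\Gamma\}$ has positive probability. On this event, (U), (10) and (11) show that $I$ is good for all large $L$. Fix $L$ such that $I$ is good with positive probability.

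By the ergodic theorem, there is a deterministic $c>0$ such that, for large $n$, the interval $[in,(i+1)n]$ contains disjoint good blocks $I_0<\dots<I_{2q}$ with $q\ge cn$, all at distance at least $L$ from its ends.

**Step 3: decay.** Let $x$ be confined and minimizing on this interval, and let $0<j<2q$. Define two paths as follows, using on each block its own $\eta$.

| | before $I_{j-1}$ | on $I_{j-1}$ | in between | on $I_{j+1}$ | after $I_{j+1}$ |
|---|---|---|---|---|---|
| $z$ | $x^*$ | $x^*+\eta\delta$ | $x$ | $x^*+(1-\eta)\delta$ | $x^*$ |
| $z'$ | $x$ | $x^*+(1-\eta)\delta$ | $x^*$ | $x^*+\eta\delta$ | $x$ |

Then
$$\mathcal E(z)+H(z')-H(x)=\Theta_{I_{j-1}}(x)+\Theta_{I_{j+1}}(x).$$
We have $H(z')\ge H(x)$, and $z=x$ on $I_j$. So (8) gives
$$\mu_{I_j}(x)\le\mathcal E(z)\le\tfrac14\big(\mu_{I_{j-1}}(x)+\mu_{I_{j+1}}(x)\big).$$
All the $\mu_{I_j}(x)$ are at most $1$. Iterating gives $\mu_{I_q}(x)\le2^{-q}$. Hence $|w_k(x,x')|\le4\Gamma2^{-q}$ at the first step $k$ of $I_q$. ∎

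To prove Theorem 2, let $j=\lfloor n/2\rfloor$ be large. Both $\hat X^n$ and $\hat X$ are confined and minimizing on $[j,2j]$. Exchange their tails at the time $k$ given by Proposition 6, and let $z$ be the path that follows $\hat X^n$ and then $\hat X$. The other resulting path cannot decrease $U_n$, so $\hat{\mathcal E}(z)\le e^{-\lambda_0j}$. By Lemma 5,
$$\hat\kappa_m|\hat X^n_m-\hat X_m|^2\le e^{-\lambda_0j}.$$
This proves the theorem with $\lambda=\lambda_0/4$. ∎

## 5. Proof of Theorem 3

Assumption (A2) holds with $V=0$ and $b_k=C(1+|Y_k|)$, so every path is confined. The score is $-h$, and Theorem 1 gives a unique ground state $x^*$.

### 5.1 Preliminaries

In both cases,
$$\sup_{T>0}\operatorname{osc}\alpha^T<\infty,\qquad |\alpha^T-\alpha|\le CT\quad(0<T\le1).\tag{12}$$
Only (HJ) needs comment. The function $\theta(x)=\sum_je^{-|x+j|^2/2T}$ satisfies $e^{-|x|^2/2T}\theta(0)\le\theta(x)\le\theta(0)$. The lower bound follows by pairing $j$ with $-j$, and the upper bound holds because the Fourier coefficients are positive. Hence $\operatorname{osc}\alpha^T\le d/8$. For the second estimate, $e^{(\alpha-\alpha^T)/T}$ is at least $1$, increases with $T$, and is bounded at $T=1$.

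In case (HJ) the cost $\alpha$ has corners. We check that $x^*$ stays away from them. Lift $x^*$ to $\mathbb R^d$ so that the branch $j=0$ is optimal at every step, and put
$$\phi_j(\xi)=\tfrac12|\xi-x^*_{k-1}-v+j|^2+\gamma_k(\xi)+\tfrac12|x^*_{k+1}-\xi-v|^2 .$$
The Hessian of $\phi_j$ is bounded by $P_k=C(1+|Y_k|)$. By minimality, $\phi_j(\xi)\ge\phi_0(x^*_k)$ for all $j$ and $\xi$. Thus $\nabla\phi_0(x^*_k)=0$ and $\nabla\phi_j(x^*_k)=j$. Evaluating $\phi_j$ at $x^*_k-j/P_k$ gives
$$\phi_j(x^*_k)-\phi_0(x^*_k)\ge|j|^2/(2P_k).$$
If each argument of $\alpha$ moves by at most $1/(8P_k)$ from $(x^*_{k-1},x^*_k)$, branch $j$ still exceeds branch $0$ by at least $|j|^2/(4P_k)$. In that neighbourhood $\alpha$ is quadratic, and
$$|\alpha^T-\alpha|\le T\sum_{j\ne0}e^{-|j|^2/(4P_kT)}.\tag{13}$$
So Section 4 applies in both cases.

In (3) we may now take $K=\mathbb T^d$, with $M$ independent of $r$. Choose $r=\tau^{1/(p+2)}$. The moment assumptions give $\int^\infty\pi_K(\tau)\,d\tau/\tau<\infty$. By (9), $\mathbb E\log(1/\kappa_0)<\infty$. The Borel–Cantelli lemma then gives, almost surely,
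$$\max_{|k|\le n}\big(\kappa_k^{-1}+|Y_k|\big)=e^{o(n)}.\tag{14}$$

Let $H^T$ be $H$ with $\alpha^T$ in place of $\alpha$. For fixed endpoints $z_s=a$ and $z_t=a'$, put
$$Z_{s,t}(a,a')=\int e^{-H^T_{s,t}(z)/T}\,dz_{s+1}\cdots dz_{t-1},\qquad A^T_{s,t}=-T\log Z_{s,t},\qquad A^0=A .$$
Define
$$D^T_{s,t}=\sup_{a,a',b,b'}\big[A^T_{s,t}(a,b')+A^T_{s,t}(b,a')-A^T_{s,t}(a,a')-A^T_{s,t}(b,b')\big].$$
We use two standard bounds:
$$\operatorname{osc}(\mathcal L^T_{s,t}\psi-\mathcal L^T_{s,t}\psi')\le D^T_{s,t}\qquad(T\ge0),\tag{15}$$
$$\operatorname{osc}(\mathcal L^T_{s,t}\psi-\mathcal L^T_{s,t}\psi')\le\tanh\!\big(D^T_{s,t}/4T\big)\operatorname{osc}(\psi-\psi')\qquad(T>0).\tag{16}$$
The first holds because $\mathcal L^T_{s,t}\psi(a')-\mathcal L^T_{s,t}\psi(b')$ lies between the extreme values of $A^T_{s,t}(\cdot,a')-A^T_{s,t}(\cdot,b')$. The second is Birkhoff's contraction theorem [2].

Exchanging the tails of two minimizers and using Proposition 6 gives, for fixed $i$ and all large $n$,
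$$D^0_{s,t}\le e^{-\lambda_0n}\quad\text{whenever }[s,t]\supset[in,(i+1)n].\tag{17}$$

### 5.2 Contraction on a logarithmic window

**Lemma 7.** *Let $\ell=\ell(T)=\lceil(2/\lambda_0)\log(1/T)\rceil$. Almost surely, for all sufficiently small $T>0$,*
$$D^T_{-2\ell,2\ell}\le T^{5/4}.$$

*Proof.* Fix an environment satisfying (14) and (17), and let $T\to0$. All estimates below are uniform in the endpoints.

On $[-2\ell,2\ell]$, the numbers $\kappa_k^{-1}$ are at most $T^{-o(1)}$, and so is the Lipschitz constant of $H$ in the supremum norm. Within distance $2T^{0.46}$ of $x^*$, the function $H$ is $C^3$ with derivatives bounded by $T^{-o(1)}$, and $|H^T-H|\le T^2$ by (13).

Call a path *nearly optimal* if $H\le A+T^{0.95}$, where $A$ is the minimum for its endpoints.

**Step 1: nearly optimal paths carry almost all the weight.** Fix a subinterval of $[-2\ell,2\ell]$ and its endpoint values. In the supremum-norm ball of radius $T^2$ around a minimizer we have $H\le A+T$. This ball has volume at least $e^{-O(\ell^2)}$. Also, $|H^T-H|\le C\ell T$ everywhere, by (12). So the fraction of $Z$ contributed by paths that are not nearly optimal is at most
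$$\exp\big(-T^{-0.05}+O(\ell^2)\big)\le T.\tag{18}$$

**Step 2: localization at times $\pm\ell$.** Let $z$ be nearly optimal on $[-2\ell,2\ell]$, with endpoints $b,b'$, and let $k=\pm\ell$. Then
$$A_{-2\ell,k}(b,z_k)+A_{k,2\ell}(z_k,b')-A_{-2\ell,k}(b,x^*_k)-A_{k,2\ell}(x^*_k,b')\le T^{0.95}.$$
Replace $b,b'$ by $x^*_{-2\ell},x^*_{2\ell}$. By (17), the left side changes by at most $D^0_{-2\ell,k}+D^0_{k,2\ell}\le2T^2$. It then equals the excess $\mathcal E$ of a finite perturbation of $x^*$ passing through $z_k$. By (8), $|z_k-x^*_k|\le T^{0.47}$.

Let $\mathcal N$ be the product of the balls of radius $T^{0.47}$ around $x^*_{-\ell}$ and $x^*_\ell$. By (18),
$$Z_{-2\ell,2\ell}(b,b')=(1+O(T))\int_{\mathcal N}Z_{-2\ell,-\ell}(b,a)\,Z_{-\ell,\ell}(a,a')\,Z_{\ell,2\ell}(a',b')\,da\,da'.\tag{19}$$

**Step 3: the middle kernel almost factorizes.** Fix $(a,a')\in\mathcal N$. Change $x^*$ only at times $-\ell$ and $\ell$, to $a$ and $a'$. Since $x^*$ is a critical point, the resulting path has $\mathcal E\le T^{0.94-o(1)}$.

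It follows that every nearly optimal path from $a$ to $a'$ on $[-\ell,\ell]$, extended by $x^*$, also has $\mathcal E\le T^{0.94-o(1)}$. By (8), it stays within $\frac12T^{0.46}$ of $x^*$.

Let $z$ be a minimizer from $a$ to $a'$, and write $H=H_{-\ell,\ell}$. By (18),
$$Z_{-\ell,\ell}(a,a')=(1+O(T))\int_{|\zeta|_\infty\le T^{0.46}}e^{-H(z+\zeta)/T}\,d\zeta,$$
where $\zeta_{\pm\ell}=0$. Both $z$ and $x^*$ are critical in the interior variables. Taylor's formula with integral remainder therefore gives
$$\big|[H(z+\zeta)-H(z)]-[H(x^*+\zeta)-H(x^*)]\big|\le T^{-o(1)}|z-x^*|_\infty|\zeta|_\infty^2\le T^{1.3}.$$
Consequently,
$$Z_{-\ell,\ell}(a,a')=(1+O(T^{0.3}))\,e^{-A_{-\ell,\ell}(a,a')/T}\int_{|\zeta|_\infty\le T^{0.46}}e^{-[H(x^*+\zeta)-H(x^*)]/T}\,d\zeta .$$
The last integral does not depend on $(a,a')$. Moreover, by (17),
$$A_{-\ell,\ell}(a,a')=A_{-\ell,\ell}(a,x^*_\ell)+A_{-\ell,\ell}(x^*_{-\ell},a')-A_{-\ell,\ell}(x^*_{-\ell},x^*_\ell)+O(T^2).$$
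So on $\mathcal N$ the kernel $Z_{-\ell,\ell}$ is a function of $a$ times a function of $a'$, up to a factor $1+O(T^{0.3})$.

Since $\mathcal N$ is a product set, (19) gives
$$Z_{-2\ell,2\ell}(b,b')=(1+O(T^{0.3}))\,\chi(b)\chi'(b')$$
for some positive functions $\chi,\chi'$ and all $b,b'$. Hence $D^T_{-2\ell,2\ell}=O(T^{1.3})$. ∎

### 5.3 Conclusion

Call a time $k$ *favourable* if $D^T_{k-2\ell(T),\,k+2\ell(T)}\le T^{5/4}$ for every $T\in(0,T_*]$. By Lemma 7, we can choose a deterministic $T_*<1$ so that this event has probability greater than $1/2$. We also require that $\ell(T)\le(3/\lambda_0)\log(1/T)$ for $T\le T_*$.

Let $(s,t)$ be $(0,n)$ or $(-n,0)$. For all $n$ beyond a random threshold, which does not depend on $T$, the following hold:

- at least $n/2$ times in $(s,t]$ are favourable;
- $D^0_{s,t}\le e^{-\lambda_0n}$;
- $H_{s,t}$ is $Cn$-Lipschitz in the supremum norm.

Let $\Omega$ denote the oscillation in Theorem 3. By (12), the one-step quantities $D^T_{k-1,k}$ are bounded by a constant $C_0$. So by (15), the oscillation is at most $C_0$ after the first step, and later steps do not increase it. There are three cases.

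**Case 1: $T\ge T_*$.** By (16), $\Omega\le C_0\tanh(C_0/4T_*)^{n-1}$.

**Case 2: $0<T<T_*$ and $n\ge40\ell$.** At least $n/4$ favourable times $k$ satisfy $[k-2\ell,k+2\ell]\subset[s+1,t]$. Among them we can select at least $n/(16\ell)$ with mutual distances at least $4\ell$. By (16), each corresponding window contracts the oscillation by a factor of at most $T^{1/4}$. Therefore
$$\Omega\le C_0T^{n/(64\ell)}\le C_0e^{-\lambda_0n/192}.$$

**Case 3: $T=0$, or $0<T<T_*$ and $n<40\ell$.** For $T=0$, (15) gives $\Omega\le e^{-\lambda_0n}$. Otherwise $T\le e^{-\lambda_0n/120}$, so $Cn\le1/T$ for large $n$. Bound $Z_{s,t}$ below by the integral over the ball of radius $T^2$ around a minimizer, and above by the maximum of the integrand. With (12), this gives
$$|A^T_{s,t}-A_{s,t}|\le CnT\log(1/T)\le Cn\sqrt T .$$
By (15),
$$\Omega\le e^{-\lambda_0n}+Cne^{-\lambda_0n/240}.$$

All three bounds decay exponentially, at deterministic rates independent of $T$. The finitely many remaining values of $n$ are covered by $\Omega\le C_0$. ∎

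## 6. Examples

In Examples 1–3, the noises $\xi_k,\zeta_k$ are independent i.i.d. sequences, and $X_0$ is an independent nondegenerate Gaussian vector. In Examples 1 and 3 the signal is ergodic, and its invariant law has a positive density and all moments [3]. The law of the model is therefore absolutely continuous with respect to that of its stationary version, and almost sure statements transfer.

**Example 1: nonlinear state space models.** Let
$$X_k=F(X_{k-1})+\xi_k,\qquad Y_k=h(X_k)+\zeta_k,$$
with nondegenerate Gaussian noises. Let $F$ be continuous, with $|F(x)|\le a|x|+C$ for some $a<1$. Let $h$ be continuous, injective and of polynomial growth.

For $a^2<\rho<1$ we have $|x'|^2\le C|x'-F(x)|^2+\rho|x|^2+C$. So (A2) holds with $V=\varepsilon|x|^2$ and $b_k=C(1+|Y_k|^2)$, and the Viterbi process exists. If $F$ and $h$ are $C^2$ and $h$ is an immersion, convergence is exponential. There is no restriction on the noise levels or on the number of posterior modes.

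**Example 2: heavy-tailed random walks.** Let $X_k=X_{k-1}+\xi_k$, where $\xi_k$ has a Student density $e^{-\phi}$. Let $Y_k=X_k+\zeta_k$ with $\zeta_k$ standard Gaussian. Condition on $X_0$ and substitute $x_k=X_k+z_k$. The costs become
$$\alpha_k(z,z')=\phi(\xi_k+z'-z),\qquad\gamma(z,\zeta_k)=\tfrac12|\zeta_k-z|^2 .$$
The environment $(\alpha_k,\zeta_k)$ satisfies (A1), and (A2) with $V=|z|^2/4$. So the MAP path converges exponentially, although the observations are not stationary.

**Example 3: partial observations with arbitrary noise.** Let
$$X_k=\mathsf FX_{k-1}+\xi_k,\qquad Y_k=\mathsf GX_k+\zeta_k .$$
Here $\mathsf F$ has spectral radius less than $1$, $\xi_k\sim N(0,\Sigma)$ with $\Sigma>0$, and $\mathsf G$ is any matrix. Let $\zeta_k$ have a bounded positive $C^2$ density $e^{-g}$, with $\mathbb E\,g(Y_0)<\infty$ in stationarity. Then (A2) holds as in Example 1, using a norm in which $\mathsf F$ is a contraction.

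We have $\nabla_x\gamma=-\mathsf G^\top\sigma$. Let $\delta$ be the difference of two ground states with equal scores, and put $q_k=\Sigma^{-1}(\delta_k-\mathsf F\delta_{k-1})$. The Euler–Lagrange equations give $q_k=\mathsf F^\top q_{k+1}$. Subexponential growth forces $q=0$, and then $\delta=0$. So there are no twins.

By Theorem 1(c), any two limit points of $\hat X^n$ have equal scores. The same argument gives $q_k=0$ for $k\ge1$. The equation at time $0$ reads $\operatorname{Cov}(X_0)^{-1}\delta_0=\mathsf F^\top q_1=0$, so $\delta=0$. Hence the Viterbi process exists, although the score need not be injective.

**Example 4: distinct observation laws are not enough.** Let $X_k=(E_k,I_k)\in\{+,-\}\times\{1,2\}$. The $E_k$ are i.i.d. fair signs. Independently, $I$ is a Markov chain with initial law $(0.49,0.51)$ and transition probabilities $P(1,2)=0.9$, $P(2,1)=0.8$.

The states $(\pm,1)$ emit $N(\pm1,1)$. The state $(+,2)$ emits a small smooth modification of the $N(1,1)$ density, changed only on $[-2,-1]$ and remaining below the $N(-1,1)$ density there. The state $(-,2)$ emits the reflection of this law.

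The four observation laws are distinct, and (A1) and (A2) hold. All transition probabilities are positive, so the filter is exponentially stable.

The MAP path takes $E_k=\operatorname{sign}Y_k$, after which the likelihood does not depend on $I$. So its $I$-component is the mode of the prior, which alternates between the two states. That mode starts at $2$ when $n$ is even. It starts at $1$ when $n$ is odd, because $0.49\cdot0.9>0.51\cdot0.8$. Thus $\hat X^n_0$ does not converge, and the score condition in Theorem 1(d) cannot be replaced by distinctness of the observation laws.
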